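# The possible shapes of directional entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor asked how the entropy of a $\mathbb Z^d$-action along a subspace depends on the subspace. We show that a function $\varphi:\mathrm{Gr}(k,d)\to[0,\infty]$ is the directional entropy of a measure-preserving $\mathbb Z^d$-action if and only if every set $\{\varphi>c\}$ is an $F_\sigma$. The action can always be taken mixing. In contrast, for a cellular automaton of any dimension and any invariant measure, the entropy along hyperplanes is the width function of a compact convex set. This answers Milnor's continuity question for hyperplanes in all dimensions, with convexity in place of continuity. We also prove that measure entropy is subadditive on commuting one-dimensional cellular automata, and we prove a conjecture of Robinson and Şahin on directional weak mixing.

## 1. Introduction

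Let $T$ be a measure-preserving $\mathbb Z^d$-action on a standard probability space, with $d\ge2$. Partitions are finite, logarithms are in base 2, and $B(r)$ is the closed Euclidean ball of radius $r$ about $0$. For $E\subset\mathbb R^d$ put $P^E=\bigvee_{z\in E\cap\mathbb Z^d}T^{-z}P$.

Let $1\le k<d$, and let $\mathrm{Gr}(k,d)$ be the space of $k$-dimensional subspaces of $\mathbb R^d$. For $V\in\mathrm{Gr}(k,d)$ choose a unit cube $C\subset V$ centred at $0$, and put $V(t,r)=tC+(B(r)\cap V^\perp)$. Milnor's *directional entropy* [M1, M2] is
$$h_T(V)=\sup_{P,\,r}\ \limsup_{t\to\infty}\ t^{-k}H\big(P^{V(t,r)}\big).$$
For $0\ne z\in\mathbb Z^d$, the Kolmogorov–Sinai entropy of $T^z$ equals $|z|\,h_T(\mathbb Rz)$.

### Previous results

Milnor introduced $h_T$ for the $\mathbb Z^{n+1}$-action on space-time diagrams of an $n$-dimensional cellular automaton, and asked whether it is continuous. After work of Sinai [Si], Park [P1, P2] proved continuity for $n=1$. Boyle and Lind [BL] obtained regularity in all dimensions within components of expansive directions. Related surface-order entropies of higher-dimensional automata were studied in [BT, Bu], with explicit formulas for permutative rules. Hu [Hu] proved $h_\mu(fg)\le h_\mu(f)+h_\mu(g)$ for commuting $C^2$ diffeomorphisms. The topological version of directional entropy, which we do not consider, can be discontinuous for cellular automata [Sm].

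For general $\mathbb Z^2$-actions, Park [P2] showed that $\{h_T=0\}$ is a $G_\delta$. Examples of Thouvenot and Weiss, of Rudolph, and of Hu show that continuity and subadditivity can fail (see [P2, RS1, Hu]).

To my knowledge, the possible functions $h_T$ had not been characterized for any pair $(k,d)$. For cellular automata with arbitrary invariant measures, continuity was not known for $n\ge2$, and convexity was not known even for $n=1$.

### New results

Call $\varphi:\mathrm{Gr}(k,d)\to[0,\infty]$ *admissible* if $\{\varphi>c\}$ is an $F_\sigma$ for every $c\geq 0$. An extension $T$ of an action $S$ on $Y$ is *relatively mixing* if, for all $f,f'\in L^2$,
$$\mathbb E(f\cdot f'\circ T^z\mid Y)-\mathbb E(f\mid Y)\cdot\mathbb E(f'\mid Y)\circ S^z\longrightarrow0\quad\text{in }L^1\text{ as }|z|\to\infty .$$

**Theorem A.** *Let $1\le k<d$. For $\varphi:\mathrm{Gr}(k,d)\to[0,\infty]$ the following are equivalent:*

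1. *$\varphi=h_T$ for some measure-preserving $\mathbb Z^d$-action $T$;*
2. *$\varphi=h_T$ for some mixing $\mathbb Z^d$-action $T$;*
3. *$\varphi$ is admissible.*

*Moreover, if $\varphi$ is admissible, every free action $S$ has a relatively mixing extension $T$ with $h_T=h_S+\varphi$ on $\mathrm{Gr}(k,d)$.*

In particular, every nonnegative continuous or semicontinuous function occurs. The zero sets of directional entropy are exactly the $G_\delta$ sets, which is the converse of Park's theorem. There is also a mixing $\mathbb Z^2$-action in which every $T^z$ has zero entropy while $h_T=1$ in almost every direction.

For the second theorem, let $\prec$ be a translation-invariant total order on $\mathbb Z^d$, with past $\Pi=\{z\prec0\}$. Put
$$e_P(a)=H\big(P\mid P^{\Pi\cap B(a)}\big).$$
Call $P$ *summable* if $\int_0^\infty e_P(a)\,da<\infty$ for some such order.

For a continuous action on a compact metric space, a half-space $\mathcal H$ is *expansive* if there is $\delta>0$ such that $\operatorname{dist}(T^zx,T^zy)\le\delta$ for all $z\in\mathcal H\cap\mathbb Z^d$ implies $x=y$. The past is such a half-space for the space-time diagrams of any cellular automaton, invertible or not. Every action with an expansive hyperplane in the sense of [BL] also has one.

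**Theorem B.** *Suppose $T$ has a summable generator $P$. Then there is a compact convex set $\Delta\subset\mathbb R^d$, with support function $\psi$, such that:*

1. *$|\xi|\,h_T(\xi^\perp)=\psi(\xi)+\psi(-\xi)$ for all $\xi\neq0$. Hence this function is a seminorm, and $h_T$ is Lipschitz on $\mathrm{Gr}(d-1,d)$.*
2. *For every convex body $K$ with nonempty interior and outer unit normal $n$,*
$$\lim_{t\to\infty}t^{1-d}H(P^{tK})=\int_{\partial K}\psi(n)\,d\mathrm{vol}_{d-1}.$$
*This is $d$ times the mixed volume of $K,\dots,K,\Delta$.*

*A summable generator exists for every invariant measure of an action with an expansive half-space, and so for cellular automata of every dimension. Summability cannot be weakened to $e_P(a)=O(1/a)$.*

**Theorem C.** *Let $f,g$ be commuting cellular automata on a one-dimensional subshift, and let $\mu$ be invariant under $f$, $g$ and the shift. Then $h_\mu(fg)\le h_\mu(f)+h_\mu(g)$.*

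Robinson and Şahin [RS2], and independently Liu, Liu and Yu [LLY], proved that the dynamical and spectral definitions of directional weak mixing agree for $\mathbb Z^2$. Proposition 8 below proves this for all subspaces in all dimensions, as conjectured in [RS2, §7].

For a weakly mixing $\mathbb Z^2$-action, the set $\mathcal N_T$ of directions that are not weakly mixing is countable [RRS]. Theorem A lets us determine the two invariants jointly.

**Corollary D.** *The pairs $(h_T,\mathcal N_T)$ arising from weakly mixing $\mathbb Z^2$-actions are exactly the pairs consisting of an admissible function and an at most countable set of directions.*

## 2. Preliminaries

For a bounded Borel set $A\subset\mathbb R^d$ put
$$\bar H_P(A)=\int_{[0,1)^d}H(P^{A+v})\,dv .$$
The integrand is $\mathbb Z^d$-periodic, so $\bar H_P$ is invariant under all real translations. It is monotone and subadditive, and $\bar H_P(A)\le H(P)\operatorname{vol}A$. Hence
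$$|\bar H_P(A)-\bar H_P(A')|\le H(P)\operatorname{vol}(A\triangle A').$$

Any cube of side $t'$ in $V$ is covered by $(1+o(1))(t'/t)^k$ translates of $tC$, as $t'\to\infty$. Therefore
$$h_{P,r}(V):=\lim_{t\to\infty}t^{-k}\bar H_P(V(t,r))=\inf_{t>0}t^{-k}\bar H_P(V(t,r)),\tag{1}$$
and this number does not depend on $C$. Formula (1) also holds, with the same proof, for entropies conditioned on an invariant $\sigma$-algebra.

A shift by $v\in[0,1)^d$ is absorbed by a bounded increase of $t$ and $r$. So $h_T=\sup_{P,r}h_{P,r}$.

**Lemma 1.** *If $P_1\le P_2\le\cdots$ and their translates generate, then $h_T=\sup_nh_{P_n,n}$. Consequently $h_T$ is always admissible.*

*Proof.* For any partition $Q$,
$$\bar H_Q(A)\le\bar H_{P_n}(A+B(n))+H(Q\mid P_n^{B(n)})\operatorname{vol}A.$$
Thus $h_{Q,r}\le h_{P_n,r+n}+(2r)^{d-k}H(Q\mid P_n^{B(n)})$. The last term tends to $0$ as $n\to\infty$, which gives the first claim.

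For fixed $t$, the number $\bar H_P(V(t,r))$ varies continuously when $V(t,r)$ is rotated. By (1), each $h_{P,r}$ is upper semicontinuous. So $\{h_T>c\}=\bigcup_{n,m}\{h_{P_n,n}\ge c+1/m\}$ is an $F_\sigma$. ∎

## 3. Convexity

### 3.1. Proof of Theorem B, parts 1 and 2

For $E\subset\mathbb R^d$ put $g(E)=H(P\mid P^{\Pi\cap E})$. If $E\supset B(a)$, then $g(E)\le e_P(a)$. If the sets $E_t$ increase to $E$, then $g(E_t)\to g(E)$ by martingale convergence.

The chain rule along $\prec$ gives $H(P^A)=\sum_{z\in A\cap\mathbb Z^d}g(A-z)$. Averaging over translates,
$$\bar H_P(A)=\int_Ag(A-x)\,dx.\tag{2}$$
Define $\psi(0)=0$ and, for $\xi\ne0$,
$$\psi(\xi)=\int_0^\infty g(\{y:\xi\cdot y\le a\})\,da .$$
This function is nonnegative and positively homogeneous. It is finite, since $\psi(\xi)\le|\xi|\int e_P$.

**Step 1: slabs.** Let $n$ be a unit vector and $V=n^\perp$. Apply (2) to $A=V(t,r)$, writing $x=tq+(r-a)n$ with $q\in C$ and $0\le a\le2r$. For $q$ in the relative interior of $C$, the set $A-x$ increases with $t$ to $\{a-2r\le n\cdot y\le a\}$. Let $t\to\infty$ and split the range of $a$ in half. This gives
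$$h_{P,r}(V)=\sum_{\pm}\int_0^rg(\{y:a-2r\le\pm n\cdot y\le a\})\,da .$$
Both integrands are at most $e_P(a)$. Let $r\to\infty$. By dominated convergence and Lemma 1,
$$h_T(n^\perp)=\psi(n)+\psi(-n).$$

**Step 2: polytopes.** Let $K$ be a convex polytope with nonempty interior, facets $F_i$ and outer unit normals $n_i$. We claim that
$$\lim_{t\to\infty}t^{1-d}\bar H_P(tK)=\Phi(K):=\sum_i\operatorname{vol}_{d-1}(F_i)\,\psi(n_i).\tag{3}$$

Up to null sets, partition $tK$ into regions according to the nearest facet hyperplane. Let $x$ lie in the $i$-th region, at distance $a$ from that hyperplane. Then $x+B(a)\subset tK$. It follows that $x=tq-an_i$ with $q\in F_i$, and that $g(tK-x)\le e_P(a)$. By (2),
$$t^{1-d}\bar H_P(tK)=\sum_i\int_{F_i}\int_0^\infty\mathbf 1[tq-an_i\in\text{region }i]\;g\big(t(K-q)+an_i\big)\,da\,dq,$$
and the integrand is at most $e_P(a)$.

Fix $a$, and fix $q$ in the relative interior of $F_i$. The indicator is $1$ for large $t$, and $t(K-q)+an_i$ increases to $\{n_i\cdot y\le a\}$. Dominated convergence proves (3).

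**Step 3: cutting a corner.** By (3), $K'\subset K$ implies $\Phi(K')\le\Phi(K)$.

Let $\xi,\eta$ be linearly independent. In their span take a parallelogram $Z$ with outer normals $\pm\xi,\pm\eta$. Obtain $Z'$ by cutting off the corner with normals $\xi,\eta$ along a line normal to $\xi+\eta$. The sides of the small removed triangle have lengths $\varepsilon|\xi|$, $\varepsilon|\eta|$ and $\varepsilon|\xi+\eta|$, for some $\varepsilon>0$.

Let $W$ be a cube of side $L$ in the orthogonal complement of the span. Then
$$0\le\Phi(Z\times W)-\Phi(Z'\times W)=\varepsilon L^{d-2}\big(\psi(\xi)+\psi(\eta)-\psi(\xi+\eta)\big)+O(L^{d-3}).$$
For $d=2$, omit $W$ and the error term. Letting $L\to\infty$ gives $\psi(\xi+\eta)\le\psi(\xi)+\psi(\eta)$. For dependent vectors this inequality follows from homogeneity and nonnegativity.

So $\psi$ is the support function of a compact convex set $\Delta$, and Step 1 gives part 1.

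For part 2, take polytopes $K',K''$ with $K'\subset\operatorname{int}K$ and $K\subset\operatorname{int}K''$. For large $t$,
$$\bar H_P(tK')\le H(P^{tK})\le\bar H_P(tK'').$$
Apply (3) and the continuity of mixed volumes. ∎

### 3.2. Expansive half-spaces give summable generators

For a cellular automaton, let $P$ be the symbol at the origin, and order space-time lexicographically with time first. Then $e_P(a)=0$ for large $a$, so $P$ is summable.

In general, let $\mathcal H=\{\omega\cdot z<0\}$ be expansive with constant $\delta$, and let $\mu$ be invariant. Order $\mathbb Z^d$ by $\omega\cdot z$, breaking ties lexicographically. Say that $x,y$ are *close on $E$* if $\operatorname{dist}(T^zx,T^zy)\le\delta$ for all $z\in E\cap\mathbb Z^d$.

By compactness there is a nonempty finite $F\subset\mathcal H\cap\mathbb Z^d$ such that closeness on $z+F$ implies $\operatorname{dist}(T^zx,T^zy)<\delta/3$. Each step from $z$ into $z+F$ lowers $\omega\cdot z$ by at least a fixed amount. Iterating, we find a constant $\kappa$ such that closeness on $\mathcal H\cap B(\kappa a)$ implies closeness on $B(a)$, for all $a\ge1$.

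Choose $N\geq 1$ with $F\subset B(N)$. For $j\ge1$ let $U_j$ be the set of pairs that are close on $B(jN)$. These are closed symmetric neighbourhoods of the diagonal, their intersection is the diagonal, and $U_{j+1}\circ U_{j+1}\circ U_{j+1}\subset U_j$. As in Fathi [Fa], the metrization lemma [Ke, Ch. 6, Lemma 12] gives a compatible metric $D$ with
$$\{D<2^{-j-1}\}\subset U_j\subset\{D\le2^{-j}\}.$$

For each $x$, the monotone function $r\mapsto\mu(B_D(x,r))$ has a finite derivative almost everywhere. Cover the space by finitely many open balls $B_D(x_i,r_i)$, each of diameter at most $\delta$ in the original metric, with each $r_i$ such a point of differentiability. Let $P$ be the partition they generate. It is a generator by expansiveness. The set
$$W_\varepsilon=\bigcup_i\{x:|D(x,x_i)-r_i|\le\varepsilon\}$$
has measure $O(\varepsilon)$.

An atom of $P^{\mathcal H\cap B(\kappa jN)}$ has $D$-diameter at most $2^{-j}$. If it meets two atoms of $P$, it therefore lies in $W_{2^{-j}}$. Hence $e_P(\kappa jN)=O(2^{-j})$, and $P$ is summable. ∎

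### 3.3. The rate $O(1/a)$ is not enough

Let $\alpha,\beta$ be independent Haar-random 2-adic integers, and let $\oplus$ be digitwise addition modulo 2. Give the site $(m,n)$ the *address* $(\alpha+m)\oplus(\beta+n)$. Attach an independent fair bit to each address. At $(m,n)$ record this bit and the parities of the 2-adic valuations of $\alpha+m$ and $\beta+n$. This is a stationary field. Let $P$ be its symbol at the origin, and order sites by $n$ and then by $m$.

The parities at $(-m,0)$ for $1\le m\le2^{j+1}$ determine $\alpha\bmod2^j$. Indeed, suppose $\alpha\bmod2^i$ is known. Among four consecutive $m$ with $2^i\mid\alpha-m$, some $m$ gives a valuation of parity different from $i$. For any such $m$ we have $2^{i+1}\mid\alpha-m$. The same argument applies to $\beta$.

If $\beta\not\equiv0\pmod{2^j}$, these two residues locate a site $(m,-1)$ with $|m|<2^j$ and with the same address as the origin. The two parities at the origin can be read at $(0,-1)$ and $(-1,0)$. So $e_P(2^{j+1})\le2^{-j}$.

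The bits in a row are independent, so $h(T^{(2,0)})\ge2$.

Now consider a digit where $\alpha+m$ and $\beta+n$ agree. Flipping it in both numbers preserves the address and moves the site along $(1,1)$. If $\ell$ of the first $J$ digits agree, this produces $2^\ell$ sites with the same address within $2^J$ steps. Since $\mathbb E\,2^{-\ell}=(3/4)^J$, a diagonal segment of $L$ sites has at most $2^{J+1}+(3/4)^JL$ distinct addresses on average. As $J$ is arbitrary and the odometer has zero entropy, $h(T^{(1,1)},P)=0$. The translates of $P$ generate, so $h(T^{(1,1)})=0$.

Using the digits that disagree gives $h(T^{(1,-1)})=0$ in the same way. So the triangle inequality fails. This completes the proof of Theorem B. ∎

### 3.4. Proof of Theorem C

We measure the flow of information into half-lines, an idea going back to Sinai and Park. Write $x^+=(x_i)_{i\ge0}$ and $x^-=(x_i)_{i\le0}$. For a $\mu$-preserving automaton $f$ of radius $\rho$, put
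$$I(f)=H\big((fx)^+\mid x^+\big)+H\big((fx)^-\mid x^-\big).$$
In each term all but $\rho$ symbols are determined, so $I(f)$ is finite. The inequality $H(U\mid W)\le H(U\mid U')+H(U'\mid W)$ and the invariance of $\mu$ give $I(fg)\le I(f)+I(g)$. Since $(fg)^m=f^mg^m$, it suffices to prove
$$h_\mu(f)=\lim_{m\to\infty}I(f^m)/m.\tag{4}$$

Let $P_w$ be the partition by $x_{[-w,w]}$. Given $P_w$, only the $m\rho$ leftmost and $m\rho$ rightmost symbols of $(f^mx)_{[-w,w]}$ can be undetermined. By shift invariance and martingale convergence,
$$m\,h_\mu(f)=\lim_wh_\mu(f^m,P_w)\le\limsup_wH(f^{-m}P_w\mid P_w)\le I(f^m).$$

Conversely, fix $w\ge\rho$ and put $a_n^\pm=H\big((f^nx)^\pm\mid(f^jx)^\pm,\ 0\le j<n\big)$. We claim that
$$H\Big(f^{-n}P_w\ \Big|\ \bigvee_{0\le j<n}f^{-j}P_w\Big)\ge a_n^++a_n^-.$$
First reveal the $\rho$ leftmost symbols at time $n$. Enlarging the conditioning to the half-lines $[-w,\infty)$ at times $j<n$ shows that they cost at least $a_n^+$. Next reveal the $\rho$ rightmost symbols. The half-lines $(-\infty,w]$ at times $j<n$ determine everything known so far, so these cost at least $a_n^-$. This proves the claim.

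The chain rule gives $\sum_{n=1}^m(a_n^++a_n^-)\ge I(f^m)$. Hence $h_\mu(f,P_w)\ge\limsup_m I(f^m)/m$, which proves (4). ∎

## 4. Realization

The construction uses a hierarchy of tiles. A tile of level $j$ carries $b_j$ bits, which are a generic linear function of the bits of its parent tile. The information visible along a plane is then governed by the level that covers the plane most cheaply. So $h_T$ becomes a lower limit of geometric costs, and we can prescribe those costs.

The use of random linear maps to attain a min-cut bound comes from network coding [ACLY, Ho]. The lower bound is modelled on the mass distribution principle for Hausdorff measure.

Throughout this section $\varphi$ is admissible.

### 4.1. Writing $\varphi$ as a lower limit of costs

The first lemma is classical. We include a proof.

**Lemma 2.** *There are continuous functions $f_n:\mathrm{Gr}(k,d)\to(0,\infty)$ with $\liminf_n f_n=\varphi$.*

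*Proof.* For rational $q>0$ write $\{\varphi>q\}=\bigcup_iE_{q,i}$ with $E_{q,i}$ closed. Enumerate the functions $q\mathbf 1_{E_{q,i}}$, and let $\varphi_n$ be the maximum of the first $n$. Then $\varphi_n$ is upper semicontinuous and $\varphi_n\uparrow\varphi$.

For $n,m\ge1$ and $c\in\{1/n,2/n,\dots,n\}$, put
$$\tau_{n,c}(V)=1/\operatorname{dist}(V,\{\varphi_n\ge c\})\in[0,\infty],$$
where the distance to the empty set is $\infty$, and put
$$f_{n,c,m}(V)=c+(n+m)\min\{1,\operatorname{dist}(\tau_{n,c}(V),[m-1,m])\}.$$
These functions are continuous and positive. List them in any order.

Suppose $a>\varphi(V)$. For each large $n$ some $c$ lies in $(\varphi(V),a)$. Then $\tau_{n,c}(V)<\infty$, so $f_{n,c,m}(V)=c<a$ for some $m$. Thus infinitely many of the functions are below $a$ at $V$.

Suppose $a<\varphi(V)$ and $f_{n,c,m}(V)\le a$. Apart from the finitely many triples with $n+m\le a$, this forces $m-2<\tau_{n,c}(V)<m+1$. Hence $\varphi_n(V)<c\le a$. This bounds $n$, and then leaves finitely many $c$ and $m$. Thus only finitely many of the functions are at most $a$ at $V$. ∎

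A *box* is a closed $d$-dimensional rectangular parallelepiped in any orientation. For a box $D$ and a weight $c>0$, define lower and upper costs by
$$\ell(V)=\frac c{\sup_x\operatorname{vol}_k(D\cap(V+x))},\qquad u(V)=\frac{c\,\operatorname{vol}_{d-k}(\pi_{V^\perp}D)}{\operatorname{vol}D},$$
where $\pi_W$ is orthogonal projection onto $W$. Fubini's theorem gives $\ell\le u$, and $u$ is continuous.

**Lemma 3.** *There are boxes $D_j$ centred at $0$ and weights $c_j>0$ whose costs satisfy $\liminf_j\ell_j=\liminf_ju_j=\varphi$ everywhere.*

*Proof.* Let $f>0$ be continuous and let $0<\varepsilon<1$. Given $V_0$, take centred unit cubes $C\subset V_0$ and $C'\subset V_0^\perp$. Give the box $D^\gamma=C+\gamma C'$ the weight $f(V_0)$. Then $u(V_0)=f(V_0)$.

We claim that $\ell\ge(1-\varepsilon)f$ everywhere once $\gamma$ is small. Otherwise there are $\gamma_m\to0$, $V_m\to V$ and points $x_m$ with
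$$\operatorname{vol}_k\big(D^{\gamma_m}\cap(V_m+x_m)\big)>\frac{f(V_0)}{(1-\varepsilon)f(V_m)}.$$

If $V=V_0$, the left side is at most $\operatorname{vol}_k(\pi_{V_m}D^{\gamma_m})$, which tends to $1$. The right side tends to $1/(1-\varepsilon)$, a contradiction.

If $V\ne V_0$, choose unit vectors $w_m\in V_m$ converging to a vector outside $V_0$. Chords of $D^{\gamma_m}$ parallel to $w_m$ have length $O(\gamma_m)$, and the boxes have bounded diameter. So the left side tends to $0$, again a contradiction. This proves the claim.

By compactness, finitely many such weighted boxes satisfy
$$(1-\varepsilon)f\le\min\ell\le\min u\le(1+\varepsilon)f,$$
where the minima are over the family. Apply this to $f_n$ from Lemma 2 with $\varepsilon=1/(n+1)$, and concatenate the finite families. ∎

### 4.2. The hierarchy

Let $S$ be a free action on $(Y,\nu)$. Put $\varepsilon_j=2^{-j}$ and $R_0=0$. We choose inductively:

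- scales $s_j$;
- measurable sets $Y_j\subset Y$;
- for $j\ge2$, linear maps $M_{j,a}:\mathbb F_2^{b_j}\to\mathbb F_2^{b_{j-1}}$, one for each $a\in F_j$.

Here
$$K_j=s_jD_j,\qquad F_j=K_j\cap\mathbb Z^d,\qquad b_j=\lceil c_js_j^k\rceil,\qquad R_j=R_{j-1}+\max_{x\in K_j}|x| .$$
The first three requirements are as follows.

**(C1)** $B(R_{j-1}+j+\sqrt d)\subset\varepsilon_jK_j$ and $b_j\le(1+\varepsilon_j)c_js_j^k$.

**(C2)** The sets $S^aY_j$, $a\in F_j$, are disjoint. The complement of their union has measure at most $\varepsilon_j/\#(B(R_{j-1})\cap\mathbb Z^d)$.

**(C3)** For $j\geq2$ and distinct $a,a'\in F_j$, the map $(M_{j,a},M_{j,a'})$ is onto $\mathbb F_2^{b_{j-1}}\times\mathbb F_2^{b_{j-1}}$.

Comparing lattice points with unit cubes, (C1) gives, for $\lambda\ge\varepsilon_j$,
$$(\lambda-\varepsilon_j)^d\operatorname{vol}K_j\le\#(\lambda K_j\cap\mathbb Z^d)\le(\lambda+\varepsilon_j)^d\operatorname{vol}K_j.\tag{5}$$

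Fix $y\in Y$. A *$j$-cell* is a site $z\in\mathbb Z^d$ with $S^zy\in Y_j$, and its *tile* is $z+F_j$. Tiles of the same level are disjoint. The *parent* of a $(j-1)$-cell $w$ is the $j$-cell whose tile contains $w$, if there is one. Children and ancestors have the corresponding meanings.

The fourth requirement concerns ranks. Fix a level $i$ and a box $A$. For each $j$-cell $z$ with $j\ge i$, define a space $U_j(z)$ of linear forms on $\mathbb F_2^{b_j}$. Let $U_i(z)$ consist of all forms if $z\in A$, and let it be $0$ otherwise. For $j>i$ let
$$U_j(z)=\sum_{w\text{ child of }z}\{\lambda\circ M_{j,w-z}:\lambda\in U_{j-1}(w)\}.$$
Put $\rho_j(z)=\dim U_j(z)$. For $j>i$ define the *defect*
$$\delta_j^{i,A}(y,z)=\min\Big\{b_j,\sum_{w\text{ child of }z}\rho_{j-1}(w)\Big\}-\rho_j(z)\ \ge0,$$
and set it to $0$ if $z$ is not a $j$-cell.

The defect depends on $A$ only through $A\cap(z+B(R_j))\cap\mathbb Z^d$, and it vanishes when that set is empty. Also $\delta_j^{i,A}(y,z)=\delta_j^{i,A-z}(S^zy,0)$.

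**(C4)** For all $i<j$ and all boxes $A$,
$$(6R_j)^{d-k}\int\delta_j^{i,A}(y,0)\,d\nu(y)\le\varepsilon_j.$$

**Lemma 4.** *Given the levels below $j$, conditions (C1)–(C4) can be met for every sufficiently large $s_j$.*

*Proof.* Implied constants may depend on $j$, $D_j$, $c_j$ and the lower levels, but not on $s_j$. Condition (C1) is immediate.

For (C2), tile $\mathbb R^d$ by translates of $(1+\gamma)K_j$, where $\gamma=O(1/s_j)$ and $B(\sqrt d)\subset\gamma K_j$. Move each centre to a nearest lattice point. This gives disjoint lattice translates of $F_j$ of density $1-O(1/s_j)$. By the Rokhlin lemma [KW], $S$ has towers shaped like arbitrarily large cubes, with arbitrarily small complement. Packing our translates into such a cube gives $Y_j$.

For $j\ge2$, choose the matrices $M_{j,a}$ independently and uniformly at random. Condition (C3) fails with probability at most $(\#F_j)^2\,2^{2b_{j-1}-b_j}$. This is less than $1/2$ for large $s_j$.

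Fix $i$, $A$ and $y\in Y_j$. Distinct children of $0$ use distinct matrices, and the spaces $U_{j-1}(w)$ do not depend on these matrices. So $U_j(0)$ is spanned by $m=\sum_w\rho_{j-1}(w)$ independent uniform forms.

Put $p=\min(m,b_j)$ and $q=\max(m,b_j)$. Then the defect $\delta$ is distributed as the dimension of the kernel of a uniform linear map $\mathbb F_2^p\to\mathbb F_2^q$. Hence
$$\mathbb E\,2^\delta=1+(2^p-1)2^{-q}\le2 .$$

Half-spaces cut out at most $(n+1)^{d+1}$ subsets of an $n$-point set, and a box is an intersection of $2d$ half-spaces. So the number $N$ of distinct pairs $(i,\,A\cap B(R_j)\cap\mathbb Z^d)$ is at most polynomial in $s_j$.

Sum $\nu(Y_j)^{-1}\int_{Y_j}2^\delta\,d\nu$ over these pairs. By Markov's inequality, the sum is at most $8N$ with probability at least $3/4$. Fix matrices for which both this bound and (C3) hold. Jensen's inequality gives, for all $i$ and $A$,
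$$\int\delta_j^{i,A}(y,0)\,d\nu\le\nu(Y_j)\log(8N)=O(s_j^{-d}\log s_j).$$
Since $R_j=O(s_j)$ and $k\ge1$, condition (C4) holds for large $s_j$. ∎

### 4.3. The action

Let $\Omega=\prod_{j\ge1}(\mathbb F_2^{b_j})^{\mathbb Z^d}$, a compact group. We call the coordinates $x_{j,z}$ *labels*. For $y\in Y$, the *level-$j$ constraints* are
$$x_{j,w}=\begin{cases}M_{j+1,w-z}\,x_{j+1,z}&\text{if $w$ is a $j$-cell with parent $z$,}\\0&\text{otherwise.}\end{cases}$$
Let $G_y^J$ be the closed subgroup defined by the constraints of levels $j<J$, and let $G_y=\bigcap_JG_y^J$. Write $\mu_y^J$ and $\mu_y$ for their Haar measures.

Under $\mu_y^J$, the labels of levels at least $J$ are independent and uniform. On any finite set of coordinates, the projections of the groups $G_y^J$ decrease, and by compactness they eventually equal the projection of $G_y$. So each finite-dimensional marginal of $\mu_y^J$ eventually equals that of $\mu_y$. In particular, $y\mapsto\mu_y$ is measurable.

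Let $\mu$ and $\mu^J$ be the measures on $Y\times\Omega$ with marginal $\nu$ and these fibre measures. They are invariant under
$$T^n(y,x)=\big(S^ny,(x_{j,z+n})_{j,z}\big).$$
The required extension is $(T,\mu)$. Let $P_i$ be the partition according to $x_{i,0}$.

**Lemma 5.** *$h_T\le h_S+\varphi$.*

*Proof.* Let $Q$ be a partition of $Y$, let $P=P_1\vee\dots\vee P_i$, and fix $r$ and $j>\max(i,r)$. Let $Q'$ be the partition generated by $Q$ and $Y_1,\dots,Y_j$. For a bounded set $A$ put $A'=A+B(R_{j-1})+K_j$.

The partition $(Q')^{A+B(R_j)}$ determines the $j$-cells in $A'$. It also determines the cells of level at most $i$ in $A$, and their ancestors up to level $j$. Given this information, each label recorded by $P^A$ is either $0$ or a known function of the label of a $j$-cell in $A'$. Therefore
$$\bar H_{Q\vee P}(A)\le\bar H_{Q'}(A+B(R_j))+b_j\,\nu(Y_j)\operatorname{vol}A'.$$

Take $A=V(t,r)$. By (C1), $A'\subset tC+(1+\varepsilon_j)K_j$. So
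$$\limsup_{t\to\infty}t^{-k}\operatorname{vol}A'\le(1+\varepsilon_j)^{d-k}\operatorname{vol}_{d-k}(\pi_{V^\perp}K_j).$$
Using $\nu(Y_j)\le1/\#F_j$, (C1) and (5), we obtain
$$h_{Q\vee P,r}(V)\le h_S(V)+\frac{(1+\varepsilon_j)^{d-k+1}}{(1-\varepsilon_j)^d}\,u_j(V).$$
Take the lower limit in $j$ and apply Lemmas 3 and 1. ∎

**Lemma 6.** *$h_T\ge h_S+\varphi$.*

*Proof.* Fix $V$. Since $h_T\ge h_S$, we may assume $\varphi(V)>0$. Let $0<\theta<\varphi(V)$. By Lemma 3, every large $i$ satisfies
$$\theta(1+\varepsilon_j)^k\le\ell_j(V)\quad\text{for all }j\ge i.\tag{6}$$
Fix such an $i$, and put $r=R_i+\sqrt d$.

Extend the edge directions of $C$ to an orthonormal basis of $\mathbb R^d$. For $t>0$ and $v\in\mathbb R^d$, let $\Sigma=tC+v$. Let $A$ be the box $\Sigma+[-r,r]^d$, written in this basis. Then
$$A\subset V(t+2r,r\sqrt d)+v.$$

We use the ranks and defects associated with $i$ and $A$. Let $J>i$. Under $\mu_y^J$, the labels $(x_{i,z})_{z\in A}$ are a linear image of independent uniform level-$J$ labels. Their entropy is the rank of this map:
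$$H_{\mu_y^J}(P_i^A)=\sum_{z\ J\text{-cell}}\rho_J(z).\tag{7}$$

*Sending mass up the hierarchy.* Give each site $p\in\mathbb Z^d$ the mass $\theta\operatorname{vol}_k(\Sigma\cap(p+[0,1)^d))$. The total mass is $\theta t^k$. Send the mass of $p$ to the $i$-cell whose tile contains $p$, then to its parent, and so on. Discard it if the next cell does not exist. Let $m_j(z)$ be the mass reaching the $j$-cell $z$.

If the mass of $p$ is discarded on the step to level $j$, then some site of $p+B(R_{j-1})$ lies in no level-$j$ tile. By (C2), this has probability at most $\varepsilon_j$. Hence
$$\int\sum_zm_J(z)\,d\nu\ge(1-2\varepsilon_i)\theta t^k.\tag{8}$$

All sites sending mass to a $j$-cell $z$ lie in $z+K_j+B(R_{j-1})$. By (C1), their unit cubes lie in $z+(1+\varepsilon_j)K_j$. The definition of $\ell_j$ and (6) give
$$m_j(z)\le\theta(1+\varepsilon_j)^ks_j^k\,c_j/\ell_j(V)\le b_j.\tag{9}$$

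*Comparing mass with rank.* If $m_i(z)>0$, then $z$ is within distance $r$ of $\Sigma$. So $z\in A$ and $\rho_i(z)=b_i$. Thus $m_i\le\rho_i$ at every $i$-cell.

For $j>i$, the mass $m_j(z)$ is the sum of the masses of the children of $z$. By (9) and the definition of the defect,
$$\big(m_j(z)-\rho_j(z)\big)^+\le\delta_j^{i,A}(y,z)+\sum_{w\text{ child of }z}\big(m_{j-1}(w)-\rho_{j-1}(w)\big)^+ .$$
Summing over cells and iterating,
$$\sum_z\rho_J(z)\ge\sum_zm_J(z)-\sum_{j=i+1}^J\sum_z\delta_j^{i,A}(y,z).\tag{10}$$

For $j>i$ we have $R_j\ge r\geq\sqrt d$. So $A+B(R_j)$ contains at most $(t+6R_j)^k(6R_j)^{d-k}$ lattice points. By (C4), the expected total defect at level $j$ is at most $\varepsilon_j(t+6R_j)^k$. Combining this with (7), (8) and (10),
$$H_{\mu^J}(P_i^A\mid Y)\ge(1-2\varepsilon_i)\theta t^k-\sum_{j=i+1}^J\varepsilon_j(t+6R_j)^k.\tag{11}$$

*Passing to the limit.* Put $\theta_i=(1-2\varepsilon_i)\theta-\varepsilon_i$. Keep $J$ fixed, average (11) over $v$, divide by $t^k$ and let $t\to\infty$. By the conditional form of (1), the resulting entropy rate is an infimum over $t$. Hence, for **every** $t>0$,
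$$\int_{[0,1)^d}H_{\mu^J}\big(P_i^{V(t,r\sqrt d)+v}\mid Y\big)\,dv\ge\theta_it^k .$$
Now keep $t$ fixed and let $J\to\infty$. The finite-dimensional fibre marginals converge, so bounded convergence gives the same inequality for $\mu$.

For a partition $Q$ of $Y$ and a bounded set $E$,
$$H((Q\vee P_i)^E)\ge H(Q^E)+H(P_i^E\mid Y).$$
Hence $h_T(V)\ge h_{Q,r'}(V)+\theta_i$ for all $r'\ge r\sqrt d$. Take the supremum over $Q$ and $r'$. Then let $i\to\infty$ and $\theta\uparrow\varphi(V)$. ∎

**Lemma 7.** *$T$ is a relatively mixing extension of $S$.*

*Proof.* Call a cell *complete* if it has ancestors at all higher levels. Under $\mu_y^J$, every complete cell has a uniform label, and two distinct complete cells of the same level have independent labels. This follows by downward induction from level $J$. If the two parents differ, use the surjectivity of each $M_{j,a}$. If they coincide, use (C3). Letting $J\to\infty$, the same holds under $\mu_y$.

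Let $f,f'$ depend only on the labels $x_{l,z}$ with $l\le i$ and $|z|\le i$. For $j>i$, let $E_j$ be the set of $y$ for which $B(i+R_{j-1})\cap\mathbb Z^d$ lies in the tile of one complete $j$-cell. By (C1), (C2) and (5),
$$\nu(E_j)\ge(1-\varepsilon_j)\Big(\frac{1-2\varepsilon_j}{1+\varepsilon_j}\Big)^d-2\varepsilon_j\longrightarrow1 .$$
The term $2\varepsilon_j$ bounds the probability of a missing ancestor, as in (8).

For $y\in E_j$, both $f$ and $f'$ are functions on $G_y$ of the label of that one cell. Suppose $y\in E_j$, $S^ny\in E_j$ and $|n|>2R_j$. Then $f$ and $f'\circ T^n$ depend on the labels of two distinct complete $j$-cells, so they are independent under $\mu_y$.

This proves the required convergence for $f$ and $f'$. It extends to all of $L^2$ by multiplying by bounded functions of $y$, taking linear combinations, and approximating. ∎

### 4.4. End of the proof of Theorem A

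Lemmas 5–7 prove the last assertion. Lemma 1 gives (1)⇒(3), and (2)⇒(1) is trivial. A relatively mixing extension of a mixing action is mixing. So for (3)⇒(2) we need only a free mixing action $S_0$ with $h_{S_0}\equiv0$.

Let $z\in\mathbb Z^d$ act on a compact quotient $\mathrm{SL}_{d+1}(\mathbb R)/\Gamma$ by the unipotent matrix $\left(\begin{smallmatrix}I&z\\0&1\end{smallmatrix}\right)$. This action $S_0$ is mixing by the Howe–Moore theorem [HM], and hence essentially free. The map $S_0^z$ has Lipschitz constant $O(1+|z|^2)$.

Let $Q$ be a partition with piecewise smooth boundaries. Cut the manifold into $R^{O(1)}$ pieces of diameter at most $R^{-d-2}$. For each $z\in B(R)$, the piece containing $y$ determines the $Q$-atom of $S_0^zy$ outside a set of measure $O(R^{-d})$. Hence $H(Q^{B(R)})=O(\log R)$. Lemma 1 gives $h_{S_0}\equiv0$. ∎

## 5. Directional weak mixing

Let $L\subset\mathbb R^d$ be a nonzero proper subspace, let $r>0$, and put $L(r)=\{z\in\mathbb Z^d:\operatorname{dist}(z,L)<r\}$. Following [LX], call $f\in L^2$ *$L$-almost periodic* if $\{f\circ T^z:z\in L(r)\}$ is precompact. By an *$L^\perp$-coset* we mean the image in $\mathbb T^d$ of a translate of $L^\perp$.

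The two definitions compared in [RS2] are the following.

- $T$ is *dynamically* weakly mixing along $L$ if every set with an $L$-almost periodic indicator is null or conull.
- $T$ is *spectrally* weakly mixing along $L$ if no spectral measure $\sigma_f$ with $\int f=0$ gives positive mass to an $L^\perp$-coset.

**Proposition 8.** *A function $f$ is $L$-almost periodic if and only if $\sigma_f$ is carried by countably many $L^\perp$-cosets. Consequently the two notions of directional weak mixing agree for every $d$ and $L$.*

*Proof.* Regard $\sigma_f$ as a measure on $[0,1)^d\subset\mathbb R^d$. For $v\in\mathbb R^d$ put $\chi_v(u)=e^{-2\pi iv\cdot u}$. The spectral theorem identifies $f\circ T^z$ with $\chi_z\in L^2(\sigma_f)$. Multiplication by the functions $\chi_v$ is a strongly continuous unitary representation of $\mathbb R^d$.

The return times of the translation action of $L$ on $\mathbb T^d$ to a neighbourhood of $0$ are relatively dense in $L$. So $L(r)$ and $L$ are at finite Hausdorff distance. A compact subset of $\mathbb R^d$ moves a compact set of vectors within a compact set. Hence $\{\chi_z:z\in L(r)\}$ is precompact if and only if $\{\chi_v:v\in L\}$ is.

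By the classical Koopman–von Neumann theorem for the group $L$, the latter holds if and only if the orthogonal projection of $\sigma_f$ to $L$ is purely atomic. This says that $\sigma_f$ is carried by countably many translates of $L^\perp$. Each $L^\perp$-coset lifts to countably many such translates, so the first claim follows.

If a nontrivial set $E$ has an $L$-almost periodic indicator, apply the first claim to $\mathbf 1_E-\mu(E)$. This gives a coset of positive mass.

Conversely, suppose some coset has positive mass. Spectral projection onto it gives a nonzero $L$-almost periodic $f$ with $\int f=0$. Some set $\{\operatorname{Re}f>c\}$ or $\{\operatorname{Im}f>c\}$ is then nontrivial. Its indicator is an $L^2$-limit of Lipschitz functions of $f$, so it is $L$-almost periodic. ∎

*Proof of Corollary D.* Necessity follows from Lemma 1 and [RRS].

For sufficiency, first observe that a relatively mixing extension adds no $L$-almost periodic functions. Indeed, if $f$ is one, then so is $f-\mathbb E(f\mid Y)$. Its translates along $L(r)$ are precompact and tend weakly to $0$, so it vanishes. In particular, the extension adds no eigenfunctions. By Theorem A, it now suffices to find a free weakly mixing $S$ with $h_S\equiv0$ and with $\mathcal N_S$ equal to a given countable set $\mathcal N$.

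Let $(u_t)$ be the horocycle flow of a compact hyperbolic surface. It has Lebesgue spectrum on the functions of mean zero. For $L\in\mathcal N$ with unit normal $n_L$, put $S_L^z=u_{n_L\cdot z}$. Let
$$S=S_0\times\prod_{L\in\mathcal N}S_L .$$
This action is free. The estimate in §4.4 applies to each finite subproduct, so $h_S\equiv0$ by Lemma 1.

On functions of mean zero, the spectral type of $S$ is the sum of the convolutions of the spectral types of finitely many distinct factors. There are three kinds of terms.

- The type of $S_L$ is the image of Lebesgue measure on $L^\perp$. It is nonatomic and charges a coset only for the direction $L$.
- A convolution involving two different $S_L$ is absolutely continuous on $\mathbb T^2$, so it charges no coset.
- The type of $S_0$ charges no coset, by mixing and Proposition 8. Neither does any convolution involving it.

So $S$ is weakly mixing and $\mathcal N_S=\mathcal N$. ∎

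## 6. Two remaining questions

Theorem A treats one dimension $k$ at a time. For $d\ge3$, we do not know which families of functions on the different Grassmannians can be realized by a single action. We also do not know whether an expansive $k$-plane forces $h_T$ to be continuous on $\mathrm{Gr}(k,d)$ when $1<k<d-1$.

## References

[ACLY] R. Ahlswede, N. Cai, S.-Y. R. Li, R. W. Yeung, *Network information flow*, IEEE Trans. Inform. Theory 46 (2000).

[BL] M. Boyle, D. Lind, *Expansive subdynamics*, Trans. Amer. Math. Soc. 349 (1997).

[BT] F. Blanchard, P. Tisseur, *Entropy rate of higher-dimensional cellular automata*, arXiv:1206.6765.

[Bu] D. Burguet, *Rescaled entropy of cellular automata*, arXiv:2005.08585.

[Fa] A. Fathi, *Expansiveness, hyperbolicity and Hausdorff dimension*, Comm. Math. Phys. 126 (1989).

[HM] R. Howe, C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. 32 (1979).

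[Ho] T. Ho et al., *A random linear network coding approach to multicast*, IEEE Trans. Inform. Theory 52 (2006).

[Hu] H. Hu, *Some ergodic properties of commuting diffeomorphisms*, Ergodic Theory Dynam. Systems 13 (1993).

[Ke] J. L. Kelley, *General Topology*, Van Nostrand, 1955.

[KW] Y. Katznelson, B. Weiss, *Commuting measure-preserving transformations*, Israel J. Math. 12 (1972).

[LLY] C. Liu, K. Liu, T. Yu, *Directional ergodic theorems, ergodicity, and weak mixing for $\mathbb Z^2$-actions*, arXiv:2611.10409.

[LX] C. Liu, L. Xu, *Directional Kronecker algebra for $\mathbb Z^q$-actions*, arXiv:2105.03130.

[M1] J. Milnor, *Directional entropies of cellular automaton-maps*, in Disordered Systems and Biological Organization, Springer, 1986.

[M2] J. Milnor, *On the entropy geometry of cellular automata*, Complex Systems 2 (1988).

[P1] K. K. Park, *Continuity of directional entropy*, Osaka J. Math. 31 (1994).

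[P2] K. K. Park, *On directional entropy functions*, Israel J. Math. 113 (1999).

[RRS] E. A. Robinson, Jr., J. Rosenblatt, A. A. Şahin, *Directional ergodicity, weak mixing and mixing for $\mathbb Z^d$- and $\mathbb R^d$-actions*, Indag. Math. (2024).

[RS1] E. A. Robinson, Jr., A. A. Şahin, *Rank one $\mathbb Z^d$ actions and directional entropy*, arXiv:0809.1626.

[RS2] E. A. Robinson, Jr., A. A. Şahin, *Directional weak mixing and directional Kronecker for $\mathbb Z^2$-actions*, arXiv:2611.10761.

[Si] Ya. G. Sinai, *An answer to a question by J. Milnor*, Comment. Math. Helv. 60 (1985).

[Sm] J. Smillie, *Properties of the directional entropy function for cellular automata*, in Lecture Notes in Math. 1342, Springer, 1988.
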